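\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.05in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\RR{\mathbb R}
\newcommand\ZZ{\mathbb Z}
\newcommand\FF{\mathbb F}
\newcommand\sM{\mathbb M}
\newcommand\cW{\mathcal W}
\newcommand\cL{\mathcal L}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\LL{L\log\log L}
\newcommand\Fol{\operatorname{Fol}}
\newcommand\len{\operatorname{len}}

\begin{document}
\title{Pointwise ergodic theorems for spheres and balls\\ beyond free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every word metric on a non-elementary hyperbolic group, and more generally for every Cayley graph with a contracting element, the uniform averages on spheres converge almost everywhere along arithmetic progressions in every probability measure preserving action. Convergence holds in $\LL$. This improves on $L\log L$ even for free groups, and no larger Orlicz class is possible for the free group of rank two. We also show that the ball averages of a cocompact group of isometries of a negatively curved Hadamard manifold are pointwise ergodic in $L\log L$, which answers a question of Bowen and Nevo.

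The results on word metrics rest on two facts. First, a maximal inequality for the powers of a Markov operator, whose cost is the entropy lost by the function, forces convergence in $\LL$. Second, spheres are governed by finitely many operators which satisfy such an inequality.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background: ergodic theorems for geometric averages}

Let a countable group $\Gamma$ act on a standard probability space $(X,\mu)$, preserving the measure (a \emph{p.m.p.\ action}). Put $\pi(\gamma)f(x)=f(\gamma^{-1}x)$, and $\zeta f=\sum_\gamma\zeta(\gamma)\pi(\gamma)f$ for a finite measure $\zeta$ on $\Gamma$. For a subgroup $\Lambda$, let $\EE[f|\Lambda]$ be the conditional expectation on the $\Lambda$-invariant sets. Probability measures $\zeta_r$ are \emph{pointwise ergodic} in a class of functions if $\zeta_rf\to\EE[f|\Gamma]$ a.e., for every p.m.p.\ action and every $f$ in the class.

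\subsubsection{General groups.}
Bowen and Nevo \cite{BN13} constructed pointwise ergodic families in $L\log L$ for every group having an essentially free, weakly mixing, amenable action of stable type $III_1$. Vaes and Wahl \cite{VW18} later found such an action for every countably infinite group. The weights in these families come from F\o lner sets in a Maharam extension, and there is no reason for them to be uniform. In \cite[\S4.4]{BN13} it is asked whether the uniform averages on balls are pointwise ergodic when $\Gamma$ acts cocompactly on a negatively curved manifold. For locally symmetric spaces this is known in $L^p$, $p>1$, by spectral methods \cite{GN10}.

\subsubsection{Free and hyperbolic groups.}
For a free group with a free basis, the averages on spheres of even radius converge a.e.\ in $L^p$, $p>1$, by Nevo and Stein \cite{NS94}, and in $L\log L$ by Bufetov \cite{Bu02}. Tao \cite{Ta15} showed that they can diverge in $L^1$. Bufetov, Klimenko and Series \cite{BKS} extended the $L\log L$ theorem to Fuchsian groups with certain geometric generating sets.

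For general hyperbolic groups and word metrics, convergence has been proved for Ces\`aro means of spheres \cite{BKK12,BN15}, under strong mixing assumptions \cite{FN98}, and for finite actions \cite{Bo10}. The closest result to ours is \cite{BN15}. It gives the $L\log L$ maximal inequality for balls. When the horofunction boundary equals the Gromov boundary, it also gives a pointwise ergodic family of non-uniform measures on spherical shells. As far as we know, convergence of the uniform averages has remained open, even for free groups with arbitrary generating sets.

\subsection{Statement of the main results}

Let $\Gamma$ act \emph{geometrically} (isometrically, properly and cocompactly) on a proper geodesic space $(Y,d)$ with base point $o$. Put $|\gamma|=d(o,\gamma o)$ and $B_r=\{\gamma:|\gamma|\le r\}$, and let $\beta_r$ be the uniform probability measure on $B_r$. When $Y$ is a Cayley graph we take $o=e$, and $\sigma_n$ is the uniform probability measure on the sphere $S_n$.

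An element $k\in\Gamma$ is \emph{contracting} if $n\mapsto k^no$ is a quasi-isometric embedding and the balls disjoint from $\langle k\rangle o$ have nearest point projections to $\langle k\rangle o$ of uniformly bounded diameter. We write $f\in\LL$ if $\int|f|\log\log(3+|f|)<\infty$.

\begin{thm}\label{thm:word}
Let $\Gamma$ be a group which is not virtually cyclic, with a finite symmetric generating set whose Cayley graph has a contracting element. For example, let $\Gamma$ be a non-elementary hyperbolic group with any finite symmetric generating set. Then there are an integer $p\ge1$, a normal subgroup $\Lambda$ of finite index and probability measures $c_0,\dots,c_{p-1}$ on $\Gamma/\Lambda$ such that, for every p.m.p.\ action and every $f\in\LL$,
$$\lim_{n\to\infty}\sigma_{pn+j}f=\sum_{q\in\Gamma/\Lambda}c_j(q)\,\pi(q)\EE[f|\Lambda]\qquad\text{a.e.}$$
The same holds for $\beta_{pn+j}$, with other measures $c_j$. In particular, if $\Lambda$ acts ergodically then $\sigma_nf$ and $\beta_nf$ converge a.e.\ to $\int f\,d\mu$.
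\end{thm}

It follows that $\sigma_n*\zeta$ is pointwise ergodic in $\LL$, where $\zeta$ is uniform on a transversal of $\Lambda$. These measures are supported on shells of bounded width. No assumption is made on the type of a boundary action or on the horofunction boundary. The integrability condition cannot be weakened:

\begin{thm}\label{thm:sharp}
Let $\Psi:[0,\infty)\to[0,\infty)$ be convex, with $\Psi(0)=0$ and $\Psi(t)=o(t\log\log t)$. For the free group $\FF_2$ with its standard generators there are a p.m.p.\ action and $f\ge0$ such that $\int\Psi(f)\,d\mu<\infty$ and $\sup_n\sigma_nf=\infty$ a.e.
\end{thm}

The next theorem answers the question from \cite{BN13}.

\begin{thm}\label{thm:cat}
Let $\Gamma$, not virtually cyclic, act geometrically on a proper $\mathrm{CAT}(0)$ space. Suppose that the translation lengths of the contracting elements generate a dense subgroup of $\RR$. Then $\{\beta_r\}$ is pointwise ergodic in $L\log L$. So are the uniform measures on the shells $B_r\setminus B_{r-a}$, for each fixed $a>0$.

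This applies to every geometric action on a complete, simply connected, negatively curved manifold of dimension at least two.
\end{thm}

Our method also enlarges the class $L\log L$ in the classical theorem of Rota and Stein \cite{Ro62,St61}. This gives a result for all countable groups.

\begin{thm}\label{thm:rota}
If $P$ is a self-adjoint Markov operator on a standard probability space, then $P^{2n}f$ converges a.e.\ for every $f\in\LL$. Consequently, if $\zeta$ is a symmetric probability measure on a countable group, with generating support and $\zeta(e)>0$, then its convolution powers are pointwise ergodic in $\LL$.
\end{thm}

\subsection{About the hypotheses}

Theorem \ref{thm:word} covers non-elementary relatively hyperbolic groups with arbitrary finite generating sets; see \cite[\S1.1]{Ya19} for this and other examples. In a negatively curved manifold with a geometric action, every element of infinite order is contracting. The hypothesis on translation lengths in Theorem \ref{thm:cat} then holds by \cite[Theorems 4 and 5]{Ri17}, because the manifold is not a tree.

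The period $p$ is needed, as the sign character of $\FF_2$ shows. The measures $c_j$ need not be uniform. For $\FF_2\times\ZZ/2$, generated by the standard generators of the two factors, $\sigma_n$ projects to the measure $(3/4,1/4)$ on $\ZZ/2$ when $n\ge2$.

Some geometric hypothesis is also needed. Consider the lamplighter group $(\ZZ/2)\wr\ZZ$ with generators $\{t,at\}^{\pm1}$. An element with cursor at $i$, whose lamps force excursions of lengths $l,r$ beyond the interval between $0$ and $i$, has length $|i|+2l+2r$. There are at most $2^{|i|+l+r}$ such elements. So $|S_n|\le8\cdot2^n$, the cursor is typically near $\pm n$, and it equals $n$ for $2^n$ elements. If the group acts through a Bernoulli shift $T$ of $\ZZ$, then $\sigma_n1_E\ge\frac181_E\circ T^{-n}$, while $\sigma_n1_E\to\mu(E)$ weakly. For $0<\mu(E)<1/8$ there is therefore no a.e.\ convergence along any progression.

We prove optimality of $\LL$ only for $\FF_2$. We do not know whether Theorem \ref{thm:cat} holds in $\LL$, and we do not treat actions that are not cocompact.

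\subsection{Organization of the paper}

In \S\ref{sec:markov} we prove a convergence theorem for Markov operators and deduce Theorem \ref{thm:rota}. In \S\ref{sec:geometry} we collect facts on contracting elements and prove a maximal inequality for balls. Theorems \ref{thm:word}, \ref{thm:sharp} and \ref{thm:cat} are proved in \S\ref{sec:word}, \S\ref{sec:sharp} and \S\ref{sec:cat}. The constants implicit in $\lesssim$ and $\asymp$ never depend on the function being averaged or on running parameters such as times and radii.

\section{Ergodic theorems for Markov operators}\label{sec:markov}

\subsection{The entropy inequality}

Let $(\Omega,m)$ be a standard finite measure space. A \emph{Markov operator} $P$ is given by a transition kernel for which $m$ is stationary. Put $\sM F=\sup_{n\ge0}P^n|F|$. For $\eta>0$ let
$$\varphi(a)=\varphi_\eta(a)=(a+\eta)\log(1+a/\eta),\qquad\Phi(F)=\int\varphi(F)\,dm.$$
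The function $\varphi$ is convex and $\varphi(2a)\le2\varphi(a)+2a$. We will use the inequalities
\begin{equation}\label{eq:phi}
\varphi(a+b)\le\varphi(a)+\varphi(b)+a+b,\qquad\varphi(a)\le a\big(1+\log(1+a/\eta)\big),
\end{equation}
and the non-negative quantity
\begin{equation}\label{eq:breg}
\partial(a,b):=\varphi(a)-\varphi(b)-\varphi'(b)(a-b)=(a+\eta)\log\frac{a+\eta}{b+\eta}-(a-b).
\end{equation}

\begin{defn}
$P$ satisfies the \emph{entropy inequality} with constant $K$ if, for all bounded $F\ge0$, all $\eta>0$ and all $\ell\ge1$,
\begin{equation}\label{eq:ent}
\int\Big(\max_{n\le\ell}P^nF-K\eta\Big)_+dm\le K\big(\|F\|_1+\Phi(F)-\Phi(P^\ell F)\big).
\end{equation}
\end{defn}

The goal of this section is the following result.

\begin{thm}\label{thm:markov}
Suppose $P$ satisfies the entropy inequality with constant $K$. There is $p\ge1$, depending only on $K$, such that:
\begin{enumerate}
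\item[(a)] for every bounded $F$ and every $j$, $P^{pn+j}F$ converges a.e.\ as $n\to\infty$;
\item[(b)] for every $F\in\LL$, $\sM(F1_{\{|F|>A\}})\to0$ a.e.\ as $A\to\infty$.
\end{enumerate}
Hence (a) holds for all $F\in\LL$.
\end{thm}

The entropy inequality will be obtained from a form of Doob's inequality.

\begin{lem}\label{lem:doob}
Let $(Y_j)$ be the Markov chain of $P$ started at $\omega$, let $F\ge0$ be bounded, and put $M^*=\max_{j\le\ell}P^{\ell-j}F(Y_j)$. Then
$$\EE_\omega(M^*-2\eta)_+\le4P^\ell F(\omega)+2\big(P^\ell(\varphi\circ F)-\varphi(P^\ell F)\big)(\omega).$$
The last bracket is non-negative, with integral $\Phi(F)-\Phi(P^\ell F)$.
\end{lem}

\begin{proof}
The sequence $M_j=P^{\ell-j}F(Y_j)$ is a martingale, so $t\,\PP(M^*>t)\le2\EE[M_\ell;M_\ell>t/2]$. Put $\theta=M_0+\eta$ and integrate over $t>2\theta$. This gives
$$\EE(M^*-2\eta)_+\le2M_0+2\EE[M_\ell\log^+(M_\ell/\theta)].$$
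By \eqref{eq:breg}, $M_\ell\log^+(M_\ell/\theta)\le\partial(M_\ell,M_0)+M_\ell$. Finally $\EE\,\partial(M_\ell,M_0)=\EE\varphi(M_\ell)-\varphi(M_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rota}, assuming Theorem \ref{thm:markov}]
As in \cite{Ro62}, reversibility of the stationary chain gives $P^{2n}F(Y_\ell)=\EE[M_{\ell-n}|Y_\ell]\le\EE[M^*|Y_\ell]$ for $n\le\ell$. By Jensen's inequality and Lemma \ref{lem:doob}, $P^2$ satisfies \eqref{eq:ent} with $K=4$. The limits along the different residue classes agree, because $P^{2n}$ converges strongly by the spectral theorem. For convolution by $\zeta$, the number $-1$ is not an eigenvalue and the fixed vectors are the $\Gamma$-invariant ones. So $P^{2n}f$ and $P^{2n}(Pf)$ both tend to $\EE[f|\Gamma]$.
\end{proof}

\subsection{Regularity in time}

We assume \eqref{eq:ent} for the rest of \S\ref{sec:markov}. Unmarked norms are $L^2$-norms. We first show that the maximal inequality forces a power of $P$ to be a Ritt operator. For the opposite implication see \cite{LX12}.

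\begin{lem}\label{lem:ritt}
There are $K'$ and $p$, depending only on $K$, such that $\|\sM F\|\le K'\|F\|$ and $Q=P^p$ satisfies, for some $c\ge1$,
\begin{equation}\label{eq:ritt}
\|Q^n(1-Q)\|\le c/(n+1)\qquad(n\ge0).
\end{equation}
\end{lem}

\begin{proof}
Let $F\ge0$ be bounded. Applying \eqref{eq:ent} to $F1_{\{F>\eta\}}$ gives
$$\int(\sM F-(K+1)\eta)_+\lesssim\int_{\{F>\eta\}}F\,(1+\log(F/\eta)).$$
Integration over $\eta>0$ yields the $L^2$ inequality.

Fix an integer $N>16K'^2$ and put $\omega=e^{2\pi i/N}$. We claim that there is $\delta=\delta(K)>0$ such that
\begin{equation}\label{eq:gap}
\|(R-\omega)F\|\ge\delta\|F\|\quad\text{for every power }R=P^n\text{ and every complex }F.
\end{equation}
For $j\in\ZZ/N$ let $h_j(z)=|z|\,(1-\frac N{2\pi}|\arg(\omega^{-j}z)|)_+$. These functions are Lipschitz, their sum is $|z|$, and their maximum is at least $|z|/2$. Suppose $\|F\|=1$ and $\|RF-\omega F\|\le\delta\le1$. For $0\le i<N$ we have $\|R^iF-\omega^iF\|\le N\delta$. So the conditional variance $R^i|F|^2-|R^iF|^2$ has integral at most $2N\delta$, and therefore
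$$\|R^i(h_j\circ F)-h_{j-i}\circ F\|\le C_N\sqrt\delta.$$
Choose $j$ with $\|h_j\circ F\|^2\le1/N$. Then $\frac12-NC_N\sqrt\delta\le\|\sM(h_j\circ F)\|<\frac14$. This bounds $\delta$ from below and proves \eqref{eq:gap}.

If $|z|=1$ and $|z^n-\omega|\le\delta/2$, then \eqref{eq:gap} gives $\|(P-z)F\|\ge\delta\|F\|/2n$. Spectral values of a contraction on the unit circle are approximate eigenvalues. So $z$ lies outside the spectrum, and $\|(z-P)^{-1}\|\le2n/\delta$. Such an $n$ exists unless $z$ is a root of unity of order less than $2\pi/\delta$. Hence, for $p=\lceil2\pi/\delta\rceil!$, the spectrum of $Q$ meets the circle at most in $1$.

The same argument applies to $Q$, and for $z$ near $1$ we can take $n\lesssim1/|z-1|$. Thus $\|(z-Q)^{-1}\|\lesssim1/|z-1|$ on the circle. This extends to $|z|>1$ by the resolvent identity and the bound $\|(z-Q)^{-1}\|\le1/(|z|-1)$. For a bounded operator, this resolvent estimate on $|z|>1$ implies \eqref{eq:ritt}, by the theorem of Nagy and Zem\'anek \cite{NZ99}.
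\end{proof}

Note that $Q$ also satisfies \eqref{eq:ent}. For bounded $f\ge0$ put
$$u_n=Q^nf,\qquad v_n=\min(u_n,1),\qquad G_{[a,b]}=v_b-Q^{b-a}v_a.$$
As in the filling scheme (see \cite{Kr85}), $G_{[a,b]}$ records the mass that falls below level $1$ between times $a$ and $b$. We have
\begin{equation}\label{eq:G}
0\le G_{[a,b]}\le1,\qquad G_{[a,b']}=Q^{b'-b}G_{[a,b]}+G_{[b,b']},\qquad\|G_{[a,b]}\|_1=\|v_b\|_1-\|v_a\|_1.
\end{equation}
In particular $\sum_I\|G_I\|_1\le\|f\|_1$ for any family of non-overlapping intervals.

\begin{lem}\label{lem:square}
$\sum_{m\ge0}4^m\|(1-Q)Q^{2^m}v_{2^m}\|^2\lesssim\|f\|_1$.
\end{lem}

\begin{proof}
For $F\in L^2$ put $b_m(F)=(\|F\|^2-\|Q^{2^m}F\|^2)^{1/2}$, which is a seminorm. Put $D=(1-Q^{2^m})F$ and $d_m=\|D\|$. By \eqref{eq:ritt} there is a constant $r$ such that $n=2^{m+r}$ satisfies $\|Q^n(1-Q^{2^m})\|\le1/4$. Moreover $\|Q^nD\|\ge d_m-b_{m+r}(D)\ge d_m-2b_{m+r+1}(F)$. Hence
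$$d_{m+1}\ge\|Q^n(2D-(1-Q^{2^m})D)\|\ge\tfrac74d_m-4b_{m+r+1}(F).$$
Since $(d_m)$ is bounded, iteration gives $d_m\lesssim\sum_{j\ge0}(4/7)^jb_{m+j}(F)$. Now
$$(1-Q)Q^{2^m}F=\sum_{j\ge0}(1-Q)Q^{2^{m+j}}(1-Q^{2^{m+j}})F,$$
so \eqref{eq:ritt} yields
\begin{equation}\label{eq:local}
2^m\|(1-Q)Q^{2^m}F\|\lesssim\sum_{j\ge0}2^{-j}d_{m+j}\lesssim\sum_{j\ge0}(4/7)^jb_{m+j}(F).
\end{equation}

Let $E(n)=\int(2v_n-v_n^2)\in[0,2\|f\|_1]$. By \eqref{eq:G}, $\|Q^{b-a}v_a\|^2\ge\|v_b\|^2-2\|G_{[a,b]}\|_1$, that is,
$$0\le\|v_a\|^2-\|Q^{b-a}v_a\|^2\le E(b)-E(a).$$
So $E$ is increasing and $b_{m+j}(v_{2^m})^2\le E(2^{m+j+1})-E(2^m)$. The sum of this over $m$ is at most $2(j+1)\|f\|_1$. Apply \eqref{eq:local} with $F=v_{2^m}$ and use Minkowski's inequality.
\end{proof}

\subsection{The maximal inequality for bounded functions}

Let $f^*=\sup_{n\ge1}\frac1n\sum_{i<n}Q^if$. Hopf's maximal ergodic theorem says that $m\{f^*>t\}\le\|f\|_1/t$.

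\begin{prop}\label{prop:main}
Let $0\le f\le A$ and $\kappa=\log\log A\ge1$. There are functions $Z,R\ge0$ with $\|Z\|_1\lesssim\kappa\|f\|_1$ and $\|R\|^2\lesssim\|f\|_1$ such that
$$\min\Big(1,\sup_nQ^nf\Big)\lesssim f^*+Z+R+1/\kappa.$$
\end{prop}

\begin{proof}
Let $q=\lceil\log_2A\rceil+1$. Fix $k_0$ with $2^{k_0}\ge4ec$, and let $k$ be the least integer with $2^k\ge2^{k_0+1}q^2$. Then $k\asymp\kappa$. The \emph{grid points} of $J_m=[2^m,2^{m+1}]$ are the multiples of $\max(1,2^{m-k})$ that it contains.

\medskip\noindent{\bf Step 1: reduction to the grid.}
Let $m>k$, and divide $J_m$ into windows of length $w=2^{m-k_0}$. On a window $[a,a+w]$, Newton's formula writes $u_{a+i}$ as a polynomial in $i$ of degree less than $q$, plus the remainder $\sum_{l\le i-q}\binom{i-l-1}{q-1}(Q-1)^qu_{a+l}$. The remainder is bounded by
$$R_m=\Big(\frac{ew}{q-1}\Big)^{q-1}\sum_{2^m\le n<2^{m+1}}|(1-Q)^qu_n|.$$
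By \eqref{eq:ritt}, $\|Q^{2^{m-1}}(1-Q)^{q-1}\|\le(2c(q-1)/2^m)^{q-1}$. Therefore
$$\|R_m\|\le2^{1-q}\,2^m\|(1-Q)Q^{2^{m-2}}u_{2^{m-2}}\|.$$
Lemma \ref{lem:square}, applied to $f/A$, gives $\sum_m\|R_m\|^2\lesssim4^{-q}A\|f\|_1\le\|f\|_1$.

The grid spacing is at most $w/2q^2$. By Markov's inequality for the derivative of a polynomial, the maximum modulus of our polynomial on the window is at most twice its maximum modulus on the grid. Hence, on $J_m$,
$$u_n\le2\max_{\rm grid}u+3R_m.$$
For $m\le k$ every integer of $J_m$ is a grid point. The terms with $n<4$ can be included in $Z$. It remains to bound $v_n$ for grid points $n\in[2^m,2^{m+1})$ with $m\ge2$. By \eqref{eq:G},
\begin{equation}\label{eq:three}
v_n=Q^{n-2^{m-2}}v_{2^{m-2}}+Q^{n-2^m}G_{[2^{m-2},2^m]}+G_{[2^m,n]}.
\end{equation}

\medskip\noindent{\bf Step 2: the first term.}
This term is at most $u_n$, so its average over $[2^m,2^{m+1})$ is at most $2f^*$. Its total variation over this interval is a function $R'_m$ with
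$$\|R'_m\|\le2^m\|(1-Q)Q^{2^{m-2}}v_{2^{m-2}}\|.$$
So the term is at most $2f^*+R'_m$, and $\sum_m\|R_m'\|^2\lesssim\|f\|_1$ by Lemma \ref{lem:square}. We take $R=\sup_mR_m+\sup_mR'_m$.

\medskip\noindent{\bf Step 3: the other two terms.}
Take $\eta=k^{-2}$. By \eqref{eq:phi}, $\Phi(G_I)\lesssim k\|G_I\|_1$ for every interval $I$. So \eqref{eq:ent} bounds the second term of \eqref{eq:three} by $K\eta+Z'_m$, where $\|Z'_m\|_1\lesssim k\|G_{[2^{m-2},2^m]}\|_1$. These norms have sum $\lesssim k\|f\|_1$.

For the third term we use the dyadic decomposition of Rademacher and Menshov. Bisect $J_m$ repeatedly, down to the grid spacing. This gives a binary tree of intervals of depth at most $k$. The interval $[2^m,n]$ is a union of left children $I$, at most one in each generation, and $n$ lies in the right sibling $I'$ of each of them. Hence
$$G_{[2^m,n]}\le kK\eta+Z_m,\qquad Z_m=\sum_{I\text{ a left child}}\Big(\max_{i\le|I|}Q^iG_I-K\eta\Big)_+.$$
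We have $G_{I\cup I'}=Q^{|I|}G_I+G_{I'}$. So \eqref{eq:phi} gives
$$\Phi(G_I)-\Phi(Q^{|I|}G_I)\le\Phi(G_I)+\Phi(G_{I'})-\Phi(G_{I\cup I'})+\|G_{I\cup I'}\|_1.$$
When summed over the tree, the terms involving $\Phi$ on the right telescope. Thus \eqref{eq:ent} yields
$$\|Z_m\|_1\lesssim k\|G_{J_m}\|_1+\sum_{I\text{ a leaf}}\Phi(G_I)\lesssim k\|G_{J_m}\|_1.$$
We take $Z=\sum_m(Z_m+Z'_m)+\sum_{n<4}u_n$, and note that $(k+1)K\eta\lesssim1/\kappa$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:markov}]
By \eqref{eq:ritt} and the mean ergodic theorem, $Q^nF$ converges in $L^2$ to a $Q$-invariant function $F_\infty$. For every $i$ we have $\limsup_n|Q^nF-F_\infty|\le\sM(Q^iF-F_\infty)$, and the right side tends to $0$ in $L^2$. Applying this to $P^jF$ proves (a).

For (b), let $A_i=\exp\exp2^i$, and let $F_i$ be the restriction of $|F|$ to $\{A_{i-1}<|F|\le A_i\}$. Then $\sum_i2^i\|F_i\|_1<\infty$. Fix $j<p$ and apply Proposition \ref{prop:main} to $f_i=P^jF_i$, with $\kappa=2^i$. The resulting series $\sum Z$ and $\sum R$ converge in $L^1$ and $L^2$ respectively. By Hopf's inequality and the Borel--Cantelli lemma, almost everywhere $f_i^*\le2^{-i/2}$ for all large $i$. Hence $\sum_i\sup_nQ^nf_i<\infty$ a.e. Summing over $j$ gives $\sum_i\sM F_i<\infty$ a.e., which implies (b).
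\end{proof}

\section{Groups with a contracting element}\label{sec:geometry}

\subsection{Projections and growth}

In this section $\Gamma$ is not virtually cyclic and acts geometrically on $Y$, with a contracting element $k$. Choose $\Delta$ so that every point is within $\Delta$ of $\Gamma o$. Let $\tau=\tau(k)=\lim|k^n|/n$. For $y\in Y$ let $j_k(y)$ be any integer $j$ for which $k^jo$ is a nearest point of $\langle k\rangle o$ to $y$.

We use the following standard properties of contracting elements; see \cite[\S2]{Ya19}. The first two hold for a suitable integer $C$.
\begin{enumerate}
\item[(C1)] If $j_k(y')-j_k(y)\ge C$, then every geodesic between $y$ and $y'$ passes within $C$ of $k^io$ for all $j_k(y)\le i\le j_k(y')$.
\item[(C2)] $\big|d(y,k^io)-d(y,\langle k\rangle o)-\tau|i-j_k(y)|\big|\le C$. In particular $j_k$ is coarsely Lipschitz.
\item[(C3)] There are conjugates $k_1,\dots,k_4$ of $k$ such that any two of the sets $\langle k_i\rangle o$ have bounded neighborhoods only with bounded intersection.
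\end{enumerate}
Here (C2) follows from (C1), which makes the sequence $|k^n|$ additive up to a bounded error. We take one constant $C$ for $k$ and all the $k_i$, and write $j_i=j_{k_i}$. We also use Theorems B and C of Yang \cite{Ya19}:
\begin{enumerate}
\item[(G1)] There are $h,w>0$ such that $|B_r|\asymp|B_r\setminus B_{r-w}|\asymp e^{hr}$ for $r\ge0$.
\item[(G2)] There is $\epsilon>0$ with the following property. Fix $\gamma^*\in\Gamma$, and say that a geodesic \emph{avoids} $\gamma^*$ if there is no $t\in\Gamma$ with both $to$ and $t\gamma^*o$ within $\epsilon$ of it. Then the set of $\gamma$ for which some geodesic from $o$ to $\gamma o$ avoids $\gamma^*$ has exponential growth rate less than $h$.
\end{enumerate}

The next lemma is a version of the extension lemma of \cite{Ya19}.

\begin{lem}\label{lem:ext}
There is $K_0$ such that every $y\in Y$ satisfies $|j_i(y)|\le K_0$ for all but at most one $i$. There are also $D_0$ and a finite set $E_0\subset\Gamma$ such that, for all $g,v,v'\in\Gamma$, some $a\in E_0$ has the following property: all geodesics from $o$ to $gavo$ and to $gav'o$ pass within $D_0$ of $go$.
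\end{lem}

\begin{proof}
Suppose $|j_i(y)|$ and $|j_{i'}(y)|$ exceed $K_0\ge C$. By (C1), a geodesic from $o$ to $y$ passes within $C$ of $k_i^{\pm K_0}o$ and of $k_{i'}^{\pm K_0}o$, for suitable signs. By (C2) these two points are at a distance bounded independently of $K_0$. For large $K_0$ this contradicts (C3).

Now choose $i$ so that $|j_i|\le K_0$ at $g^{-1}o$, $vo$ and $v'o$, and put $a=k_i^{2K_0+C}$. By (C1), geodesics from $g^{-1}o$ to $avo$ or $av'o$ pass within $C$ of $k_i^{K_0}o$.
\end{proof}

\subsection{The maximal inequality for balls}

For hyperbolic groups the following theorem is due to Bowen and Nevo \cite{BN15}. Our proof is a finite version of their covering argument on horospheres.

\begin{thm}\label{thm:max}
In every p.m.p.\ action, $f\mapsto\sup_r\beta_r|f|$ is bounded on $L^s$ for $s>1$, and from $L\log L$ to $L^1$.
\end{thm}

\begin{proof}
Fix a large $N$, and a geodesic from $o$ to $\gamma o$ for each $\gamma\in B_N$. Let $\mathrm{Sh}(g)$ be the set of $\gamma\in B_N$ whose geodesic passes within $D_0$ of $go$. Suppose $\mathrm{Sh}(g)$ meets $\mathrm{Sh}(g')$ and $|g|\le|g'|$. Then $d(go,g'o)\le|g'|-|g|+4D_0$, so
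$$\mathrm{Sh}(g')\subset gB_{N-|g|+6D_0}.$$
The set on the right has $\lesssim e^{h(N-|g|)}$ elements. By the Vitali covering argument, the operator
$$\cM\phi(\gamma)=\max_{g:\,\gamma\in\mathrm{Sh}(g)}e^{-h(N-|g|)}\sum_{\gamma'\in\mathrm{Sh}(g)}|\phi(\gamma')|$$
on $B_N$ is of weak type $(1,1)$ and bounded on $\ell^\infty$, uniformly in $N$.

For $f\ge0$ put $\phi_y(\gamma)=f(\gamma^{-1}y)$ and $\hat f(\gamma,x)=\cM\phi_{\gamma x}(\gamma)$. The map $(\gamma,x)\mapsto(\gamma,\gamma x)$ preserves $\beta_N\times\mu$. So, by interpolation, $f\mapsto\hat f$ satisfies the asserted inequalities, with values in functions on $B_N\times X$. It suffices to prove that $\beta_rf(x)\lesssim\sum_\gamma\beta_N(\gamma)\hat f(\gamma,x)$ for $r\le N$.

Let $\rho=N-r/2-\Delta-\max_{E_0}|a|$. Each $\gamma$ lies in $\mathrm{Sh}(g)$ for boundedly many $g\in B_\rho\setminus B_{\rho-w}$. Hence
$$\sum_\gamma\beta_N(\gamma)\hat f(\gamma,x)\gtrsim e^{-hN-hr/2}\sum_sn(s)f(s^{-1}x),$$
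where $n(s)$ counts the pairs $(g,\gamma)$ with $g\in B_\rho\setminus B_{\rho-w}$ and $\gamma,\gamma s\in\mathrm{Sh}(g)$. Any $s\in B_r$ can be written as $v^{-1}v'$ with $|v|,|v'|\le r/2+\Delta$. For each $g$, Lemma \ref{lem:ext} supplies the pair $(g,gav)$. So $n(s)\gtrsim e^{h(N-r/2)}$, as required.
\end{proof}

\section{Ergodic theorems for word metrics}\label{sec:word}

In this section $Y$ is a Cayley graph as in Theorem \ref{thm:word}, and $\lambda=e^h$. By submultiplicativity and (G1), $1\le\lambda^{-n}|S_n|\lesssim1$. A word $w$ has length $|w|$ and represents the element $\bar w$. We code spheres by an automaton, following the approach of Grigorchuk and Bufetov (see \cite{Bu02,BKK12}). Our automaton may be infinite, and it need not have any symmetry.

\subsection{Barriers and the geodesic automaton}

Write $k_i=t_ikt_i^{-1}$ and put $\epsilon_1=\epsilon+C+1+\max|t_i|$. Fix a large integer $N$. A \emph{barrier} is a geodesic word representing an element of $B_{\epsilon_1}k^{\pm N}B_{\epsilon_1}$. By (G2), there is $\lambda_0<\lambda$ such that geodesic words of length $n$ with no barrier as a subword represent $\lesssim\lambda_0^n$ elements.

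Consider a path from $u$ to $u'$ labelled by a barrier. A vertex $x$ is \emph{behind} it if $d(x,u')=d(x,u)+d(u,u')$. A vertex $y$ is \emph{beyond} it if $d(u,y)=d(u,u')+d(u',y)$.

\begin{lem}\label{lem:barrier}
If $N$ is large enough, there is $D_1$ such that, for each such path:
\begin{enumerate}
\item[(i)] every geodesic from a vertex behind to a vertex beyond meets $uB_{D_1}$;
\item[(ii)] for each vertex $z$, either all geodesics from $z$ to vertices behind, or all geodesics from $z$ to vertices beyond, meet $uB_{D_1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Translating, and replacing $k$ by $k^{-1}$ if necessary, we may assume that $u$ and $u'$ are within $\epsilon_1$ of $e$ and $k^N$. If $x$ is behind, then $d(x,k^N)-d(x,e)\ge N\tau-C-4\epsilon_1$. By (C2) this forces $j_k(x)\le K_1$, for an integer $K_1$ independent of the large number $N$. Similarly $j_k(y)\ge N-K_1$ if $y$ is beyond. Take $N>2K_1+2C$. Then (i) follows from (C1). So does (ii), because $j_k(z)\ge K_1+C$ or $j_k(z)\le N-K_1-C$.
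\end{proof}

Order the generators. Let $w(\gamma)$ be the lexicographically least geodesic word for $\gamma$, and let $\cL$ be the set of these words. It is closed under taking subwords. For $x\in\cL$ put $\Fol(x)=\{y:xy\in\cL\}$. The following is Cannon's argument \cite{Ca84}, applied only at barriers.

\begin{lem}\label{lem:cannon}
As $xw$ ranges over the words of $\cL$ that end in a barrier $w$, there are only finitely many sets $\Fol(xw)$.
\end{lem}

\begin{proof}
Put $u=\bar x$. If $xwy\in\cL$ then $wy\in\cL$, so consider only such $y$. By Lemma \ref{lem:barrier}(i),
$$|u\bar w\bar y|=\min_{z\in B_{D_1}}\big(|uz|+|z^{-1}\bar w\bar y|\big).$$
So whether $xwy$ is geodesic depends on $x$ only through the integers $|uz|-|u|$, $z\in B_{D_1}$. Suppose it is geodesic. Any other geodesic with the same endpoints is at a vertex $uz$, $z\in B_{2D_1}$, after $|u|$ steps. Hence $xwy\notin\cL$ exactly when some $z\in B_{2D_1}$ satisfies
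$$|uz|=|u|,\qquad w(uz)<x,\qquad|z^{-1}\bar w\bar y|=|w|+|y|.$$
There are finitely many barriers, and finitely many possibilities for all the data involving $x$.
\end{proof}

Form the graph whose vertices, called \emph{states}, are the sets $\Fol(x)$. It has an edge labelled $s$ from $\Fol(x)$ to $\Fol(xs)$ whenever $xs\in\cL$. Paths from the initial state $\cL$ correspond bijectively to elements of $\Gamma$. Paths from any given state have distinct labels in $\cL$. Let $V_0$ consist of the initial state and the states in Lemma \ref{lem:cannon}.

Give a path of length $n$ the weight $\lambda^{-n}$. A state $v\in V_0$ is \emph{critical} if the loops at $v$ have infinite total weight.

\begin{defn}
A \emph{code} is a set $\cW$ of non-empty words with two properties. First, the concatenations of finite sequences in $\cW$ are geodesic, and distinct sequences represent distinct elements. Second, $R(z)=\sum_{w\in\cW}(z/\lambda)^{|w|}$ has radius of convergence greater than $1$, and $R(1)=1$. We write $\cW^*$ for the set of concatenations, and
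$$U_n=\lambda^{-n}\sum_{w\in\cW^*,\ |w|=n}\delta_{\bar w}.$$
\end{defn}

The mass of $U_n$ is a renewal sequence, so it is at most $1$. The formal inverses of the words of a code form another code. Its measures are $\check U_n(\gamma)=U_n(\gamma^{-1})$.

\begin{lem}\label{lem:renewal}
For a critical state $v$, the labels of the first-return loops at $v$ form a code, with measures $U^v_n$. There are measures $E_n,I^v_n,T^v_n$ on $\Gamma$, whose masses are summable in $n$, such that
\begin{equation}\label{eq:decomp}
\lambda^{-n}1_{S_n}=E_n+\sum_{v\text{ critical}}\ \sum_{a+b\le n}I^v_a*U^v_{n-a-b}*T^v_b.
\end{equation}
\end{lem}

\begin{proof}
Call a path an \emph{excursion} if it starts in $V_0$ and has no intermediate state in $V_0$. Its label, without the last letter, contains no barrier. So there are $\lesssim\lambda_0^n$ excursions of length $n$. Let $A(z)$ be the finite matrix of generating functions of excursions between states of $V_0$, with weights $(z/\lambda)^n$. It is holomorphic for $|z|<\lambda/\lambda_0$. So the loop series $u_v(z)=(1-A(z))^{-1}_{vv}$ is meromorphic there, and so is the first-return series $R=1-1/u_v$.

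If $v$ is critical then $R(1)=1$. Since $R$ has no pole at $1$, Pringsheim's theorem shows that its radius of convergence exceeds $1$. Thus we have a code, and $u_v(z)\gtrsim1/(1-z)$ for $0<z<1$.

Let $t_v(z)$ count the paths from $v$ that never return to $v$. Then $u_vt_v$ counts all paths from $v$, so $u_v(z)t_v(z)\lesssim1/(1-z)$. Hence $t_v(1)<\infty$.

Consider a path from the initial state which meets no critical state, except possibly at its end. Cutting at last visits splits it into at most $|V_0|$ loops at non-critical states, alternating with excursions. So these paths have finite total weight. In particular a critical state exists. Cut every other path at its first and last visits to the first critical state it meets. This gives \eqref{eq:decomp}.
\end{proof}

The next lemma says that the loops at one critical state see the whole group. For hyperbolic groups compare \cite[Lemma 4.6]{GMM18}.

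\begin{lem}\label{lem:cover}
Let $v$ be critical. There is a finite set $E\subset\Gamma$ such that, for every $\gamma\in\Gamma$, one of $\gamma,\gamma^{-1}$ lies in $E\bar wE$ for the label $w$ of some loop at $v$.
\end{lem}

\begin{proof}
Let $n$ be a large constant. By Lemma \ref{lem:ext}, choose $i'$ with $|j_{i'}(\gamma^{-1})|\le K_0$, and then $i$ with $|j_i(\gamma k_{i'}^n)|\le K_0$. The loops at $v$ have infinite weight. So by (G2) the label of some loop does not avoid $k_i^n\gamma k_{i'}^n$. After translation, and possibly reversal, a subword of it traces a geodesic from a vertex $x_0$ to a vertex $x_1$, which are within $\epsilon+1$ of $k_i^{-n}$ and $\gamma k_{i'}^n$.

The constants $K',K''$ below do not depend on $n$ or $\gamma$. We have $j_i(x_0)\le-n+K'$ and $j_i(x_1)\ge-K'$. By (C1), for large $n$ the geodesic passes within $C$ of $k_i^{-K'-N}$ and $k_i^{-K'}$. It therefore contains a barrier at bounded distance from $e$. Let $z$ be a vertex of it within $C+1$ of $k_i^{-K'}$. Then $j_{i'}(\gamma^{-1}z)\le K''$ and $j_{i'}(\gamma^{-1}x_1)\ge n-K'$. For large $n$, (C1) gives a second barrier, at bounded distance from $\gamma$.

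At the ends of these two barriers the loop is at states of $V_0$. The part of the loop between them represents an element of $B_r\gamma^{\pm1}B_r$, with $r$ bounded. Close it up to a loop at $v$ by paths of bounded length. This is possible because $V_0$ is finite and both states lie on a loop through $v$.
\end{proof}

\subsection{The ergodic theorem for a code}

\begin{prop}\label{prop:code}
For every code there is $p\ge1$ such that the following hold in every p.m.p.\ action.
\begin{enumerate}
\item[(a)] For bounded $f$ and every $j$, $U_{pn+j}f$ converges a.e.
\item[(b)] For $f\in\LL$, $\sup_nU_n(|f|1_{\{|f|>A\}})\to0$ a.e.\ as $A\to\infty$.
\end{enumerate}
\end{prop}

We begin with two normalizations. Put $\rho(w)=\lambda^{-|w|}$, which is a probability distribution on $\cW$.

First, we may assume that $q_i=\rho\{|w|>i\}$ satisfies
\begin{equation}\label{eq:tails}
\sum_{i'\ge i}q_{i'}\lesssim q_i.
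\end{equation}
This is clear if $\cW$ is finite. Otherwise fix $z_1\in(1,\lambda)$ smaller than the radius of convergence of $R$. Choose $w_0\in\cW$ so long that $R_0(z)=R(z)-(z/\lambda)^{|w_0|}$ has $R_0(z_1)>1$. Then $R_0(z_0)=1$ for some $z_0\in(1,z_1)$. The words $w_1\cdots w_jw_0$, with $j\ge0$ and $w_i\in\cW\setminus\{w_0\}$, form a code with series $(z/\lambda)^{|w_0|}/(1-R_0(z))$. The renewal theorem, applied to the probability generating function $R_0(z_0z)$, shows that its tails are $\asymp z_0^{-i}$. Its measures satisfy $U'_{n+|w_0|}=\rho(w_0)\,U_n*\delta_{\bar w_0}$. So it is enough to treat the new code.

Second, let $d$ be the greatest common divisor of the lengths. Until the end of the proof of the proposition, we put $\len w=|w|/d$ and $\theta=\lambda^d$, and we index $U_n$ and $q_n$ by $\len$. By the renewal theorem, $\cW^*$ has $\asymp\theta^n$ words with $\len w=n$, for all large $n$.

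\begin{lem}\label{lem:trunk}
There are $m_0$ and $D_2$ such that, for all $s\in\Gamma$ and $m\ge m_0$, there are $\gtrsim\theta^m$ words $g\in\cW^*$ with $\len g=m$ for which every geodesic from $e$ to $\bar gs$ passes within $D_2$ of $\bar g$.
\end{lem}

\begin{proof}
Since $\lambda_0<\lambda$, some $b\in\cW^*$ contains a barrier. Choose $a_1,a_2\in\cW^*$ of equal length with $d(\bar a_1^{-1},\bar a_2^{-1})>4(D_1+|b|)$. Consider the path labelled $ba_i$ that ends at $e$, and let $u_i$ be the start of its barrier. Then $e$ is beyond this barrier. A geodesic from $s$ to $e$ cannot meet both $u_1B_{D_1}$ and $u_2B_{D_1}$. So by Lemma \ref{lem:barrier}(ii), for one value of $i$ all geodesics from $s$ to vertices behind the barrier meet $u_iB_{D_1}$. For every word $g=g'ba_i$ with $g'\in\cW^*$, the vertex $\bar g^{-1}$ is behind the barrier. These words have the required property.
\end{proof}

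\begin{proof}[Proof of Proposition \ref{prop:code}]
Let $\Omega=X\times\{i\ge0:q_i>0\}$, where level $i$ carries the measure $q_i\mu$. Define
$$PF(x,0)=\sum_{w\in\cW}\rho(w)F(\bar w^{-1}x,\len w-1),\qquad PF(x,i)=F(x,i-1)\quad(i\ge1).$$
This is a Markov operator, and $U_nf=P^n(f\otimes1_{\{0\}})(\cdot,0)$. By Theorem \ref{thm:markov}, it suffices to prove \eqref{eq:ent} with a constant depending only on the code. Fix $F,\eta,\ell$, and put
$$F_j=P^jF,\qquad H_j=F_j(\cdot,0),\qquad\mathcal D=\|F\|_1+\Phi(F)-\Phi(F_\ell).$$

\medskip\noindent{\bf Step 1: a covering argument.}
We show that there is a constant $C'$ such that, uniformly in $0\le r\le\ell$,
\begin{equation}\label{eq:step1}
\int\Big(\max_{n\le\ell-r}U_nH_{n+r}-C'\eta\Big)_+d\mu\lesssim\mathcal D.
\end{equation}
Put $l=\ell-r$. The terms with $n>l-m_0$ have total integral at most $m_0\|F\|_1$, and we discard them. For $y\in X$ and $g\in\cW^*$ with $\len g\le l$, put
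$$H_y(g)=H_{\ell-\len g}(\bar g^{-1}y),\qquad\mathrm{Sh}(g)=\bar gB_{d(l-\len g)}\subset B_{dl}.$$
For $\gamma\in B_{dl}$ let $\cM_y(\gamma)=\max\{H_y(g):\gamma\in\mathrm{Sh}(g)\}$.

We have $\mathrm{Sh}(gg')\subset\mathrm{Sh}(g)$. So $\{\cM_y>t\}$ is covered by the sets $\mathrm{Sh}(g)$, where $g$ is minimal in the prefix order of $\cW^*$ subject to $H_y(g)>t$. The chain started at $(y,0)$ begins with the sequence $g$ with probability $\theta^{-\len g}$. For the minimal $g$ these events are disjoint, and on each of them $M^*>t$, in the notation of Lemma \ref{lem:doob}. Hence
$$\theta^{-l}\,\#\{\gamma:\cM_y(\gamma)>t\}\lesssim\PP_{(y,0)}(M^*>t).$$
Integrate over $t>2\eta$ and over $y$. By Lemma \ref{lem:doob} and the substitution $y=\gamma x$,
\begin{equation}\label{eq:Mint}
\int\theta^{-l}\sum_{\gamma\in B_{dl}}\big(\cM_{\gamma x}(\gamma)-2\eta\big)_+\,d\mu(x)\lesssim\mathcal D.
\end{equation}

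Now fix $n\le l-m_0$. For $s$ in the support of $U_n$, take the $\gtrsim\theta^{l-n}$ words $g$ with $\len g=l-n$ that Lemma \ref{lem:trunk} gives for $s^{-1}$. Then $\gamma=\bar gs^{-1}$ lies in $\mathrm{Sh}(g)$, and $H_{\gamma x}(g)=H_{n+r}(s^{-1}x)$. Each $\gamma$ arises from boundedly many pairs $(g,s)$, because $\bar g$ has a given length and lies near a given geodesic. Therefore
$$U_nH_{n+r}(x)\lesssim\theta^{-l}\sum_{\gamma\in B_{dl}}\cM_{\gamma x}(\gamma).$$
Since $|B_{dl}|\lesssim\theta^l$, \eqref{eq:Mint} implies \eqref{eq:step1}.

\medskip\noindent{\bf Step 2: long code words.}
Choose $\alpha>0$ with $\sum\rho(w)e^{2\alpha\len w}<\infty$. Let $1\le t\le\ell$ and $n=\lfloor t/2\rfloor$. Decompose the chain at its last visit $n-a$ to level $0$ up to time $n$. With $j=t-n+a$ this gives
\begin{equation}\label{eq:last}
H_t=\sum_{a=0}^nU_{n-a}\Big[\sum_{\len w>a}\rho(w)F_{j,w}\Big],\qquad F_{j,w}(x)=F_{j-1}(\bar w^{-1}x,\len w-1).
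\end{equation}
Call $w$ \emph{exceptional} at $(x,j)$ if $F_{j,w}(x)>e^{2+\alpha\len w}(H_j(x)+\eta)$. The other words contribute $\lesssim e^{-\alpha a}(H_j+\eta)$ to the bracket in \eqref{eq:last}. Let $Z_{j,a}$ be the contribution of the exceptional words.

For an exceptional word, \eqref{eq:breg} gives $\alpha\len(w)F_{j,w}\le\partial(F_{j,w},H_j)$. Since $H_j=\sum_w\rho(w)F_{j,w}$ and the chain is deterministic on the other levels,
$$\alpha\sum_a\|Z_{j,a}\|_1\le\int\sum_w\rho(w)\,\partial(F_{j,w},H_j)\,d\mu=\Phi(F_{j-1})-\Phi(F_j).$$
So $\sum_{j\le\ell}\sum_a\|Z_{j,a}\|_1\lesssim\mathcal D$. Each pair $(j,a)$ occurs in \eqref{eq:last} for at most two values of $t$. Also $j-(n-a)\in\{2a,2a+1\}$. Thus
$$\max_{t\le\ell}H_t\lesssim\eta+H_0+Z+\sum_{r\le\ell}e^{-\alpha r/2}\max_{n\le\ell-r}U_nH_{n+r},\qquad\|Z\|_1\lesssim\mathcal D.$$
With \eqref{eq:step1}, this proves \eqref{eq:ent} for the integral over level $0$.

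\medskip\noindent{\bf Step 3: the other levels.}
We have $\max_{t\le\ell}F_t(x,i)\le\sum_{i'\le i}F(x,i')+\max_{t\le\ell}H_t(x)$. By \eqref{eq:tails}, the first term has integral $\lesssim\|F\|_1$ over $\Omega$. As $\sum q_i<\infty$, this proves \eqref{eq:ent}.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:word}}

We return to the usual word length. Let $p$ be a common multiple of the periods given by Proposition \ref{prop:code} for the critical states. Let $f$ be bounded. By \eqref{eq:decomp} and dominated convergence, $\lambda^{-n}\sum_{\gamma\in S_n}\pi(\gamma)f$ converges a.e.\ along each residue class modulo $p$. Taking $f=1$ shows that $\lambda^{-n}|S_n|$ converges along each class, to a limit at least $1$. So $\sigma_{pn+j}f$ converges a.e.

To identify the limit, fix a critical state $v$, with code $\cW$. Let $\Gamma_v$ be the subgroup generated by the $\bar w$, $w\in\cW$. By Lemma \ref{lem:cover}, finitely many cosets of conjugates of $\Gamma_v$ cover $\Gamma$. By B.~H.~Neumann's lemma, $\Gamma_v$ has finite index. Let $\widetilde\Gamma_v\le\Gamma\times\ZZ/p$ be generated by the pairs $(\bar w,|w|)$. Then $\{\gamma:(\gamma,0)\in\widetilde\Gamma_v\}$ has finite index in $\Gamma$. Choose a normal subgroup $\Lambda$ of finite index contained in these subgroups, for all critical $v$.

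The limits $V_j=\lim_nU^v_{pn+j}f$, $j\in\ZZ/p$, satisfy $V_j=\sum_w\rho(w)\pi(\bar w)V_{j-|w|}$. Therefore
$$\sum_j\sum_w\rho(w)\|\pi(\bar w)V_{j-|w|}-V_j\|^2=\sum_j\Big(\sum_w\rho(w)\|V_{j-|w|}\|^2-\|V_j\|^2\Big)=0.$$
So $\pi(\gamma)V_{j-i}=V_j$ for all $(\gamma,i)\in\widetilde\Gamma_v$, and each $V_j$ is $\Lambda$-invariant. By \eqref{eq:decomp} and normality, $\lim_n\sigma_{pn+j}f$ is $\Lambda$-invariant. Since $\EE[\,\cdot\,|\Lambda]$ commutes with $\pi$, this limit equals $\lim_n\sigma_{pn+j}\EE[f|\Lambda]$. The projections of $\sigma_{pn+j}$ to $\Gamma/\Lambda$ converge, by the case $X=\Gamma/\Lambda$. Calling their limit $c_j$, we obtain the stated formula for bounded $f$.

By Lemma \ref{lem:cover}, with $E$ enlarged to be symmetric, there is a constant $r$ such that
$$\sigma_n\lesssim\sum_{a,b\in E}\ \sum_{|i|\le r}\delta_a*(U^v_{n+i}+\check U^v_{n+i})*\delta_b.$$
Apply Proposition \ref{prop:code}(b) to the code and to its inverse. It gives $\sup_n\sigma_n(|f|1_{\{|f|>A\}})\to0$ a.e., for $f\in\LL$. So the formula extends to $\LL$.

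Finally, $\beta_n=\sum_i\frac{|S_{n-i}|}{|B_n|}\sigma_{n-i}$. The coefficients are $\lesssim\lambda^{-i}$ and converge along each residue class of $n$. The statement for balls follows. \qed

\section{Optimality of $\LL$}\label{sec:sharp}

Like Ornstein \cite{Or68} and Tao \cite{Ta15}, we release masses with different time delays. As in \cite{Ta15}, the delays are produced by trees. We choose them so that each scale of a diffusion on a cycle makes a contribution of constant size.

\begin{prop}\label{prop:example}
There is $c>0$ such that, for every large $k$, there are an action of $\FF_2$ on a finite set with the uniform measure and a function $0\le f_k\le3^{4^k}$ satisfying
$$\|f_k\|_1\lesssim1,\qquad\mu\Big\{\sup_n\sigma_nf_k\ge ck\Big\}\ge1/3.$$
\end{prop}

\begin{proof}
Let $T$ be the rooted tree of depth $4^k+1$ whose non-leaf vertices all have degree $4$. The \emph{height} of a vertex is its distance to the leaves. Take the copies of $T$ indexed by $(z,e)\in\ZZ/2^k\times\ZZ/2$, and call $z$ the \emph{position}. Join each leaf in copy $(z,e)$ to the same leaf in the copies $(z\pm1,e)$ and $(z,e+1)$. The result is a $4$-regular graph. By Petersen's $2$-factor theorem it is a Schreier graph of $\FF_2$. Then $\sigma_nf(x)$ is the expectation of $f$ at the end of the non-backtracking random walk of length $n$ from $x$.

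For $z=\sum_{i<k}z_i2^i$ with $z_i\in\{0,1\}$, put $t(z)=1+\sum_iz_i4^i\le4^k$. Let $f_k=3^{t(z)}$ at the vertices of position $z$ and height $t(z)$, and $f_k=0$ elsewhere. The vertices of height $t$ form a proportion $\lesssim3^{-t}$, so $\|f_k\|_1\lesssim1$.

Start the walk at a leaf $x$ of position $z$. Up to time $4^k$ it does not reach a root, so its law is that of the walk with trees of infinite height. Call $s$ a \emph{departure} if the walk steps upward from a leaf at time $s$. Time $0$ is a departure with probability $1/4$. The pairs (displacement in $\ZZ$, elapsed time) between consecutive departures are independent and identically distributed, with exponential tails and symmetric displacement. Their law does not depend on $k$. It charges $(0,3)$, $(1,3)$ and $(1,4)$, so it is strongly aperiodic in $\ZZ^2$.

Let $g(y,s)$ be the probability of a departure at time $s$ with total displacement $y$. Let $s$ be large and $|y|\le3\sqrt s$. By the local central limit theorem, there are $\gtrsim\sqrt s$ values of $j$ for which the $j$-th departure occurs at $(y,s)$ with probability $\gtrsim1/s$. Hence $g(y,s)\gtrsim s^{-1/2}$.

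After a departure, the walk climbs directly to height $t$ with probability $3^{1-t}$. Therefore
$$\sigma_{t(z)}f_k(x)\ge\sum_{z':\,t(z')\le t(z)}g\big(z'-z,\,t(z)-t(z')\big).$$
Suppose $z_i=1$. There are $2^i$ positions $z'$ with $z'_i=0$ and the same higher digits as $z$. For each of them, $s=t(z)-t(z')$ lies in $[\frac234^i,\frac434^i]$, and $|z'-z|<2^{i+1}\le3\sqrt s$. So if $i$ exceeds a constant $i_0$, they contribute $\gtrsim1$ to the sum. At least half of the positions have at least $(k-i_0-1)/2$ such indices $i$. The leaves make up at least $2/3$ of the vertices, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
By convexity, $\int\Psi(f_k)\le\|f_k\|_1\Psi(3^{4^k})/3^{4^k}=o(k)$. Choose $k_j$ growing so fast that
$$\sum_j\frac j{k_j}\le1,\qquad\sum_j\frac j{k_j}\int\Psi(f_{k_j})<\infty.$$
On the product of the corresponding actions put $f=\sum_j(j/k_j)f_{k_j}$. Then $\int\Psi(f)<\infty$ by convexity. The events $\{\sup_n\sigma_nf_{k_j}\ge ck_j\}$ are independent and have measure at least $1/3$. Almost every point lies in infinitely many of them, so $\sup_n\sigma_nf=\infty$ a.e.
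\end{proof}

\section{Ergodic theorems for $\mathrm{CAT}(0)$ metrics}\label{sec:cat}

We now assume the hypotheses of Theorem \ref{thm:cat}. By duality, the maximal inequality reduces convergence to a uniqueness statement for equivariant measures on the Maharam extension of the boundary. The proof of uniqueness uses ideas from Roblin's classification of horospherical measures \cite{Ro03} and from Bowen's study of the stable type \cite{Bo14}. Hilbert spaces in this section are real and separable.

\subsection{Shadows and the Maharam extension}

Let $\overline Y=Y\cup\partial Y$ be the visual compactification. The function $b_z(y)=d(z,y)-d(z,o)$ extends continuously to $z\in\overline Y$. The group acts on $\overline Y\times\RR$ by
$$\gamma(z,t)=(\gamma z,\,t+b_z(\gamma^{-1}o)).$$
Let $\nu$ be a Patterson--Sullivan probability measure on $\partial Y$, so that $\frac{d\gamma_*\nu}{d\nu}(\xi)=e^{-hb_\xi(\gamma o)}$; see \cite[\S2]{Ri17}. Then $m_0=\nu\times e^{ht}dt$ is $\Gamma$-invariant.

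A contracting element $k$ is a rank one isometry \cite{BF09}. It has fixed points $k^\pm\in\partial Y$, and $k^n\to k^+$ uniformly on compact subsets of $\partial Y\setminus\{k^-\}$ \cite[Lemma III.3.3]{Ba95}. Also $b_{k^\pm}(k^{\mp1}o)=\tau(k)$. It follows that $\nu\{k^\pm\}=0$, and that every neighborhood of $k^+$ or $k^-$ has positive measure.

For $D>\Delta$, let $O(u)$ be the open set of $\xi\in\partial Y$ such that the ray from $o$ to $\xi$ comes at distance less than $D$ from $uo$. The shadows \emph{of level $n$} are those with $||u|-n|\le\Delta$. They cover $\partial Y$ with bounded multiplicity. By convexity of the metric, their diameters tend to $0$ as $n\to\infty$. On $O(u)$ we have $b_\xi(uo)=-|u|+O(D)$. Hence
\begin{equation}\label{eq:zoom}
\nu(u^{-1}E)\asymp e^{h|u|}\nu(E)\qquad\text{for }E\subset O(u).
\end{equation}

\begin{lem}\label{lem:visible}
Let $k$ be contracting. There are $D$, conjugates $k_1,k_2$ of $k$ and open neighborhoods $W_i^\pm\subset\partial Y$ of $k_i^\pm$ with the following property. For every $u\in\Gamma$ there is $i$ such that $W_i^+\cup W_i^-\subset u^{-1}O(u)$ and
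\begin{equation}\label{eq:equi}
|b_\xi(u^{-1}o)-b_{k_i^\pm}(u^{-1}o)|\le\max_{d(o,q)\le D}|b_\xi(q)-b_{k_i^\pm}(q)|\qquad(\xi\in W_i^\pm).
\end{equation}
In particular $\nu(O(u))\asymp e^{-h|u|}$.
\end{lem}

\begin{proof}
Put $y=u^{-1}o$, and choose $i\in\{1,2\}$ with $|j_i(y)|\le K_0$ by Lemma \ref{lem:ext}. The set $\{z\in\overline Y:b_z(k_i^{\pm n}o)<0\}$ is an open neighborhood of $k_i^\pm$; let $W_i^\pm$ be its intersection with $\partial Y$. If $n$ is a large constant, (C2) shows that its points $z\in Y$ satisfy $\pm j_i(z)\ge K_0+C$. By (C1) and a passage to the limit, for a suitable $D$ the ray from $y$ to any $\xi\in W_i^\pm$ comes at distance less than $D$ from $o$. This gives the inclusion. It also gives
$$b_\xi(y)=\min_{d(o,q)\le D}\big(d(y,q)+b_\xi(q)\big),$$
which implies \eqref{eq:equi}. The last assertion follows from \eqref{eq:zoom}.
\end{proof}

The next proposition shows in particular that the boundary action is weakly mixing and of stable type $III_1$ in the sense of \cite{BN13}.

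\begin{prop}\label{prop:maharam}
Let $\pi$ be an orthogonal representation of $\Gamma$ on $\cH$. Let $\Theta:\partial Y\times\RR\to\cH$ be bounded, measurable and uniformly Lipschitz in $t$, with $\Theta\circ\gamma=\pi(\gamma)\Theta$ a.e.\ for all $\gamma$. Then $\Theta$ is a.e.\ equal to an invariant vector.
\end{prop}

\begin{proof}
Fix a contracting $k$, put $\tau=\tau(k)$, and use the shadows of Lemma \ref{lem:visible}. We first note that every $E\subset\partial Y$ of positive measure satisfies
\begin{equation}\label{eq:density}
\inf_u\nu\big(u^{-1}(O(u)\setminus E)\big)=0.
\end{equation}
Indeed, take a compact $E'\subset E$ of positive measure and an open $O\supset E'$ with $\nu(O\setminus E')<\varepsilon$. For large $n$, the shadows of level $n$ that meet $E'$ lie in $O$. There are $\gtrsim\nu(E')e^{hn}$ of them. By bounded multiplicity, one of them has $e^{hn}\nu(O(u)\setminus E)\lesssim\varepsilon/\nu(E')$. Now use \eqref{eq:zoom}.

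Let $\psi$ be in the essential range of the map $\xi\mapsto\Theta(\xi,\cdot)\in C([0,2\tau];\cH)$. Fix $\delta>0$, and let $E$ be the set of $\xi$ for which $\Theta(\xi,\cdot)$ is within $\delta$ of $\psi$. Choose a sequence $u_n$ realizing \eqref{eq:density}. We may assume that the index $i$ of Lemma \ref{lem:visible} is constant along it, and we rename $k_i$ as $k$ and $W_i^\pm$ as $W^\pm$. Then $\nu(W^\pm\setminus u_n^{-1}E)\to0$. For $u=u_n$, $y=u^{-1}o$ and a.e.\ $\xi\in u^{-1}E$, equivariance gives
\begin{equation}\label{eq:profile}
\big\|\Theta(\xi,t-b_\xi(y))-\pi(u)^{-1}\psi(t)\big\|<\delta\qquad(0\le t\le2\tau).
\end{equation}

By \eqref{eq:equi} there is a neighborhood $W$ of $k^+$, independent of $n$, such that $W\cup kW\subset W^+$ and
$$|b_{k\xi}(y)-b_\xi(y)|<\delta,\qquad|b_\xi(k^{-1}o)-\tau|<\delta\qquad(\xi\in W).$$
For large $n$, a set of $\xi\in W$ of positive measure satisfies \eqref{eq:profile} at both $\xi$ and $k\xi$. For these $\xi$,
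$$k\big(\xi,t-b_\xi(y)\big)=\big(k\xi,\,t+\tau-b_{k\xi}(y)+O(\delta)\big).$$
Write $\psi'=\pi(u)^{-1}\psi$. Equivariance and the Lipschitz bound give
$$\pi(k)\psi'(t)=\psi'(t+\tau)+O(\delta)\qquad(0\le t\le\tau).$$
The same argument near $k^-$ gives $\pi(k)^{-1}\psi'(t)=\psi'(t+\tau)+O(\delta)$. Combining the two, $\|\psi(2\tau)-\psi(0)\|\lesssim\delta$. Hence $\Theta(\xi,2\tau)=\Theta(\xi,0)$ a.e.

The translates of $\Theta$ in $t$ satisfy the same hypotheses, so $\Theta$ has period $2\tau(k)$. These periods generate a dense subgroup of $\RR$. Thus $\Theta$ does not depend on $t$.

Now \eqref{eq:profile} shows that for each $\delta$ there is $i$ such that $\|\Theta(\xi)-\Theta(\xi')\|\le2\delta$ for almost all pairs in $W_i^+$. So $\Theta$ is a.e.\ constant on $W_i^+$ for some $i$, and hence on each set $k_i^{-n}W_i^+$. Every compact subset of $\partial Y\setminus\{k_i^-\}$ lies in one of these sets. So $\Theta$ is a.e.\ constant, and its value is invariant.
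\end{proof}

\subsection{Equivariant measures}

\begin{prop}\label{prop:rigid}
Let $m:C_c(\partial Y\times\RR)\to\cH$ be linear, with $m(G\circ\gamma^{-1})=\pi(\gamma)m(G)$. Suppose that
\begin{equation}\label{eq:growth}
\|m(G)\|\lesssim e^{ht}\|G\|_\infty\quad\text{whenever }G\text{ vanishes at all points with second coordinate}>t.
\end{equation}
Then $m(G)=(\int G\,dm_0)\,v$ for an invariant vector $v$.
\end{prop}

\begin{proof}
Let $\chi\in C_c([-1,1])$, extended by zero to a continuous function on $\RR$. Put $\chi_t=\chi(\cdot-t)$, and let $g\in C(\partial Y)$. Use a partition of unity subordinate to the shadows of level $n$ to split $g\otimes\chi_t$. Translating the piece over $O(u)$ by $u^{-1}$ moves its support below $t+1-|u|+2D$. So, by \eqref{eq:growth} and Lemma \ref{lem:visible},
$$\|m(g\otimes\chi_t)\|\lesssim e^{ht}\|\chi\|_\infty\sum_u\nu(O(u))\sup_{O(u)}|g|.$$
Letting $n\to\infty$ gives
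\begin{equation}\label{eq:ac}
\|m(g\otimes\chi_t)\|\lesssim e^{ht}\|\chi\|_\infty\int|g|\,d\nu.
\end{equation}

Now let $\chi$ be smooth. Hilbert spaces have the Radon--Nikodym property, so
$$m(g\otimes\chi_t)=e^{ht}\int g(\xi)\Theta(\xi,t)\,d\nu(\xi)$$
for a bounded $\Theta$. Applying \eqref{eq:ac} to differences of translates of $\chi$, we can choose $\Theta$ uniformly Lipschitz in $t$. Writing $*$ for convolution in $t$, we get $m(G*\chi)=\int G\Theta\,dm_0$. This functional is equivariant and $m_0$ is invariant, so $\Theta$ is equivariant. By Proposition \ref{prop:maharam}, it is a constant invariant vector. To conclude, let $\chi$ run through an approximate identity.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:cat}}

Let $f$ be bounded and real, with $\EE[f|\Gamma]=0$. For $\phi\in C_c(\RR)$ put
$$A_rf=e^{-hr}\sum_\gamma\phi(|\gamma|-r)\pi(\gamma)f.$$
We claim that $A_rf\to0$ a.e. These functions are uniformly bounded, and continuous in $r$. So there are measurable maps $r_j:X\to[j,\infty)$ and $s_j:X\to\{\pm1\}$ with
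\begin{equation}\label{eq:linearize}
\int s_j(x)A_{r_j(x)}f(x)\,d\mu(x)\ge\int\limsup_r|A_rf|\,d\mu-1/j.
\end{equation}
For $G\in C_c(\overline Y\times\RR)$ define $m_j(G)\in L^2(X)$ by
$$\langle m_j(G),f'\rangle=\int s_j(x)\,e^{-hr_j(x)}\sum_\gamma G\big(\gamma^{-1}(o,-r_j(x))\big)f'(\gamma^{-1}x)\,d\mu(x).$$
Note that $\gamma^{-1}(o,-r)=(\gamma^{-1}o,|\gamma|-r)$. By (G1) and Theorem \ref{thm:max}, $m_j$ is well defined and satisfies \eqref{eq:growth}, uniformly in $j$. Replacing $\gamma$ by $\gamma g$ in the sum shows that $m_j(G\circ g^{-1})=\pi(g)m_j(G)$.

Let $m$ be the weak limit of the $m_j$ along a free ultrafilter. It vanishes on $C_c(Y\times\RR)$, because $r_j\ge j$. So it depends only on the restriction of $G$ to $\partial Y\times\RR$, and Proposition \ref{prop:rigid} applies. Thus $m(1\otimes\phi)$ is invariant and $\langle m(1\otimes\phi),f\rangle=0$. This number is the limit of the left side of \eqref{eq:linearize}, which proves the claim.

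Next apply the same construction to the one-point action, with $s_j=1$ and arbitrary $r_j\to\infty$. It shows that every vague limit of $e^{-hr}\sum_\gamma\delta_{|\gamma|-r}$ has the form $ce^{ht}dt$. By (G1), $c\asymp1$. Consequently
$$\limsup_{r\to\infty}e^{-hr}\#\{\gamma:||\gamma|-r|\le\delta\}\lesssim\delta\quad(\delta\le1),\qquad\liminf_{r\to\infty}e^{-hr}|B_r\setminus B_{r-a}|>0.$$
By the first estimate we can approximate $1_{(-a,0]}$ by functions $\phi$, with an arbitrarily small error in the limit for bounded $f$. By the second, the shell averages of $f$ tend to $0$ a.e. Since $|B_{r-a}|/|B_r|\lesssim e^{-ha}$, also $\beta_rf\to0$ a.e.

This proves the theorem for bounded functions. For large $r$ the shell averages are dominated by a multiple of $\beta_r$. So Theorem \ref{thm:max} and the density of $L^\infty$ extend both statements to $L\log L$. \qed

\end{document}
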